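\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\CC}{\mathscr{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Kellogg's theorem for minimisers of mean distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
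We prove the theorem of Kellogg and Warschawski for the extremal mappings of $L^p$ mean distortion, $1<p<\infty$, and of exponential distortion. Let $f_0$ be a $\CC^{n,\alpha}$ diffeomorphism between the closures of two finitely connected plane domains with $\CC^{n,\alpha}$ boundaries, where $n+\alpha>3/2$. Among the homeomorphisms homotopic to $f_0$ relative to the boundary there is exactly one of least mean distortion, and it is a $\CC^{n,\alpha}$ diffeomorphism of the closed domains. No convexity of the domains and no smallness of the data is assumed. For $p=1$, where the functional is the Dirichlet energy of the inverse mapping, the statement is false. The main step is a bound for the distortion up to the boundary, which comes from an identity for the tangential derivative of the natural parameter of the Ahlfors--Hopf differential.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the main result}

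In what follows $\X$ and $\Y$ are bounded domains in $\mathbf C$, each bounded by finitely many disjoint Jordan curves, and $\rho$ is a positive function on $\overline\X$, regarded as a conformal metric. Let $f:\X\to\Y$ be a homeomorphism of class $W^{1,1}_{\rm loc}$ whose Jacobian $J_f$ is positive almost everywhere. Its \emph{distortion} and its \emph{mean distortion} are
\begin{equation}\label{energy}
K_f=\frac{|f_z|^2+|f_{\bar z}|^2}{|f_z|^2-|f_{\bar z}|^2},\qquad
\E_\Psi[f]=\int_\X\Psi(K_f)\,\rho^2\,d\lambda .
\end{equation}
Here $\lambda$ is Lebesgue measure and $\Psi$ is convex and increasing. For $\Psi(t)=t$ a change of variables turns \eqref{energy} into half the Dirichlet energy of $f^{-1}:\Y\to(\X,\rho)$. The integrands $\Psi(t)=t^p$ go back to Ahlfors' proof of Teichm\"uller's theorem \cite{Ah}. They connect the harmonic mappings ($p=1$) with the extremal quasiconformal mappings ($p=\infty$).

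Given a diffeomorphism $f_0:\overline\X\to\overline\Y$, always assumed to preserve orientation, let $\F(f_0)$ be the class of homeomorphisms $f:\overline\X\to\overline\Y$ as above that agree with $f_0$ on $\partial\X$ and are homotopic to $f_0$ relative to $\partial\X$. A homeomorphism of finite distortion with $K_f\in L^1$ has $J_f>0$ almost everywhere \cite{HK}, so this is the usual class of competitors. If $\F(f_0)$ contains a conformal mapping, that mapping is the minimiser, and Kellogg's theorem describes its boundary behaviour. Our aim is to show that the same description holds when there is no such mapping.

\subsection{Admissible integrands}
Let $\Psi\in\CC^\infty[1,\infty)$ with $\Psi>0$ and $\Psi'>0$, and put
\[
\varepsilon(t)=\frac{t\Psi''(t)}{\Psi'(t)},\qquad L(t)=1+\max_{[1,t]}\varepsilon .
\]
We call $\Psi$ \emph{admissible} if
\begin{equation}\label{adm}
\inf_{t\ge1}\varepsilon(t)>0\qquad\text{and}\qquad
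\lim_{t\to\infty}\frac{\Psi(t)}{t\,L(t)^N}=\infty\quad\text{for every }N .
\end{equation}
The integrands $t^p$, $p>1$, and $e^{pt}$, $p>0$, are admissible. The integrand $t$ is not.

The classical theorem, which we shall also use, is the following.

\begin{proposition}[Kellogg and Warschawski; see {\cite[Chapter 3]{Po}}]\label{kellogg}
Let $n\ge1$ and $0<\alpha<1$. A conformal mapping between bounded finitely connected domains with $\CC^{n,\alpha}$ boundaries extends to a $\CC^{n,\alpha}$ diffeomorphism of their closures.
\end{proposition}

For the Dirichlet energy between doubly connected domains, with boundary values free to slide, diffeomorphic minimisers were constructed by Iwaniec, Koh, Kovalev and Onninen \cite{IKKO}. Kalaj and Lamel \cite{KL}, and then Kalaj \cite{Ka} with the sharp exponent and a metric $\rho$, proved that such minimisers are as smooth as the boundary. Their inverses need not be.

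For superlinear $\Psi$ the Euler--Lagrange system of \eqref{energy} is quasilinear, and its coefficients blow up as $J_f\to0$. Astala, Iwaniec, Martin and Onninen conjectured that the extremals are $\CC^{1,\alpha}$ diffeomorphisms; see \cite[Conjecture 13.1]{AIMO}, \cite[Conjecture 21.2.1]{AIMb} and, for $\Psi(t)=t^p$, \cite{IMO}. Martin and Yao proved that locally quasiconformal $L^p$ minimisers are smooth \cite{MY1}. They also proved that the exponential and the $L^p$ extremals in a homotopy class of mappings between Riemann surfaces are diffeomorphisms \cite{MY3,MY4}. Guerra and Tione \cite{GT} obtained interior regularity for stationary points of conformally invariant polyconvex energies. These are interior results. As far as we know, it has not been shown for any $p>1$ that the minimiser with general $\CC^\infty$ boundary values is Lipschitz, or even quasiconformal, up to the boundary.

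Our main result is the following.

\begin{theorem}\label{main}
Let $\Psi$ be admissible. Let $n\ge1$ be an integer, $0<\alpha<1$ and $n+\alpha>3/2$. Suppose that $\X$ and $\Y$ have $\CC^{n,\alpha}$ boundaries, that $\rho\in\CC^{n-1,\alpha}(\overline\X)$ is positive and Lipschitz, and that $f_0:\overline\X\to\overline\Y$ is a $\CC^{n,\alpha}$ diffeomorphism. Then $\E_\Psi$ has exactly one minimiser $f$ in $\F(f_0)$, and
\[
f\in\CC^{n,\alpha}(\overline\X),\qquad f^{-1}\in\CC^{n,\alpha}(\overline\Y).
\]
\end{theorem}

Existence is part of the conclusion, and no regularity of $f$ is assumed in advance. For Jordan domains every boundary diffeomorphism extends to a diffeomorphism of the same class, and there is only one homotopy class. So we obtain:

\begin{corollary}
Let $1<p<\infty$ and $n+\alpha>3/2$. Every orientation preserving $\CC^{n,\alpha}$ diffeomorphism between two $\CC^{n,\alpha}$ Jordan curves has a unique homeomorphic extension that minimises $\int K_f^p\,d\lambda$. This extension is a $\CC^{n,\alpha}$ diffeomorphism of the closed domains. In particular it is bi-Lipschitz and quasiconformal.
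\end{corollary}

\begin{remark}
The restriction $p>1$ is necessary. For $0<r<1$ the harmonic mapping
\[
h(w)=\frac{r^2+|w|^2}{(1+r^2)\,\bar w}
\]
takes $\Y=\{r<|w|<1\}$ onto $\X=\{2r/(1+r^2)<|z|<1\}$. By \cite{AIM} its inverse minimises $\int K_f\,d\lambda$. The boundary values are dilations, but $J_h=0$ on $|w|=r$, so the minimiser is not Lipschitz. For thinner $\X$ there is no homeomorphic minimiser at all. Theorem~\ref{main} says that for $p>1$ nothing of this kind can occur, whatever the shape and the connectivity of the domains.
\end{remark}

\begin{remark}
The theorem covers all $\alpha$ when $n\ge2$. When $n=1$ it covers only $\alpha>1/2$; see Section~\ref{final}. No condition is imposed on the curvature of $\rho$.
\end{remark}

\subsection{Organization of the paper and outline of the proof}
We construct $f$ by the method of continuity, so the task is to estimate smooth stationary diffeomorphisms. Section~\ref{aux} collects their basic properties. Section~\ref{dist} bounds their distortion, and Section~\ref{lip} derives a $\CC^{1,\gamma}$ estimate from that bound. Theorem~\ref{main} is proved in Section~\ref{proof}. The key lemma, stated in Section~\ref{dist}, is proved in Section~\ref{key}.

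The distortion bound is the heart of the matter. A stationary mapping carries a holomorphic quadratic differential $\Phi$ on $\Y$. We differentiate the natural parameter $\int\sqrt\Phi\,dw$ along the boundary in two ways: along a vector field on $\Y$, and, after composition with $f$, along a vector field on $\X$. The results agree on the boundary. From them we build an exact $2$-form which is positive up to terms of lower order. Let $M=\max K_f$. Integration of this form over $\Y$ bounds $\sqrt{\Psi(K_f)}$ in $W^{1,2}$, which just fails to give boundedness. Integration over half-discs shows that the corresponding Dirichlet integral decays like $r^{\gamma}$, with $\gamma$ of order $1/M$. The two facts together give $\Psi(M)\le CM$, and this bounds $M$ because $\Psi$ is superlinear.

Several ingredients are borrowed. Minimality of stationary mappings follows from the length--area argument of Reich and Strebel \cite{RS}, used for similar purposes in \cite{MM,MY2,Zhu}. The elliptic equation \eqref{Teq} is a weighted form of one in \cite{MY1}. The decay estimate is a variant of Widman's hole filling \cite{Wi}. Playing a small H\"older exponent against the borderline Sobolev embedding is an idea familiar from the work of Frehse and Seregin \cite{FS}.

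\section{Auxiliary results}\label{aux}

We write $\omega=\rho^2$ and identify gradients and vector fields with complex valued functions. In Sections~\ref{aux}--\ref{lip} and \ref{key} the boundary of $\X$ is $\CC^\infty$.

\subsection{Stationary diffeomorphisms}
Let $f:\overline\X\to\overline\Y$ be a $\CC^1$ diffeomorphism and $h=f^{-1}$. Write $\mu_f=f_{\bar z}/f_z$, $K=K_f=\cosh\sigma$ with $\sigma\ge0$, and $\Lambda=e^\sigma$. Thus $\Lambda$ is the ratio of the singular values of $Df$. Define
\[
T=\frac{2\Psi'(K)\,\overline{\mu_f}}{1-|\mu_f|^2}\quad\text{on }\overline\X,\qquad
\Phi=2\,\bigl(\omega\Psi'(K)\bigr)\circ h\cdot h_w\overline{h_{\bar w}}\quad\text{on }\overline\Y .
\]
The function $\Phi$ is the \emph{Ahlfors--Hopf differential}. The correspondence $\mu_f\mapsto T$ is a diffeomorphism of the unit disc onto $\mathbf C$, and
\begin{equation}\label{R}
R:=|T|=\Psi'(K)\sinh\sigma,\qquad |\Phi\circ f|\,J_f=\omega R .
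\end{equation}

Let $F=G\circ f$. Put $\theta=\Phi/|\Phi|$, with $\theta=1$ where $\Phi=0$. The chain rule gives, at corresponding points,
\begin{equation}\label{chain}
K_F=\Lambda^{-1}K_G+\mathcal Q\sinh\sigma,\qquad
\mathcal Q=\frac{|1-\theta\mu_G|^2}{1-|\mu_G|^2}.
\end{equation}
Taking $G=w+t\varphi$ with $\varphi$ compactly supported, we find that the first variation of $\E_\Psi$ is $-2\re\int_\Y\Phi\varphi_{\bar w}\,d\lambda$. So $\Phi$ is holomorphic if and only if $f$ is a weak solution of
\begin{equation}\label{EL}
\dv\bigl(\omega\,DW(Df)\bigr)=0,\qquad W(A)=\Psi\Bigl(\frac{\|A\|^2}{2\det A}\Bigr),
\end{equation}
where $\|A\|$ is the Hilbert--Schmidt norm. We then call $f$ \emph{stationary}.

\begin{lemma}\label{min}
Let $f$ be a stationary $\CC^1$ diffeomorphism of $\overline\X$ onto $\overline\Y$. If $F\in\F(f)$ has finite mean distortion and $G=F\circ h$, then
\begin{equation}\label{stab}
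\E_\Psi[F]-\E_\Psi[f]\ge\int_\X\omega\,\Psi'(K)\,\Lambda^{-1}\,(K_G\circ f-1)\,d\lambda .
\end{equation}
In particular $f$ is the only minimiser in $\F(f)$.
\end{lemma}

\begin{proof}
By \eqref{chain}, $K_F-K=\Lambda^{-1}(K_G-1)+(\mathcal Q-1)\sinh\sigma$. In view of \eqref{R} and the convexity of $\Psi$, it suffices to prove the Reich--Strebel inequality
\begin{equation}\label{RS}
\int_\Y|\Phi|\,d\lambda\le\int_\Y|\Phi|\,\mathcal Q\,d\lambda .
\end{equation}
We include the argument because $G$ need not be quasiconformal. Assume $\Phi\not\equiv0$. Let $d$ be the distance induced by $|\Phi|^{1/2}|dw|$ on the universal cover of $\Y$. Arcs of vertical trajectories minimise this distance \cite[\S16]{St}. Lift $G$ by means of its homotopy to the identity, and let $\delta(w)$ be the distance by which the lift moves a point over $w$. Since $\Phi$ is bounded and the homotopy fixes the boundary, $\delta$ is bounded and tends to $0$ at $\partial\Y$.

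Let $j$ be the speed of the image under $G$ of a unit speed vertical trajectory, both speeds being measured in the metric $|\Phi|^{1/2}|dw|$. Almost every trajectory avoids the zeros of $\Phi$, and $G$ is locally absolutely continuous on it. For an arc of such a trajectory, of length $l$ and with ends $w_1,w_2$, we get $\int j\ge l-\delta(w_1)-\delta(w_2)$.

Now move along the trajectories with unit speed, reversing direction whenever $\partial\Y$ is reached. This defines a flow on the pairs (point, vertical direction) which preserves $|\Phi|\,d\lambda$. Since $\delta$ vanishes at the turning points, $\int j\ge l-2\sup\delta$ along almost every orbit segment of duration $l$. Integrate over the initial pair, divide by $l$ and let $l\to\infty$. The result is $\int|\Phi|\,j\,d\lambda\ge\int|\Phi|\,d\lambda$. Finally
\[
|\Phi|\,j^2=\mathcal Q\,|\Phi\circ G|\,J_G,\qquad \int_\Y|\Phi\circ G|\,J_G\,d\lambda\le\int_\Y|\Phi|\,d\lambda,
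\]
so \eqref{RS} follows from the Cauchy--Schwarz inequality.

If $\E_\Psi[F]=\E_\Psi[f]$, then $G$ is conformal by \eqref{stab}. As it fixes the boundary, it is the identity.
\end{proof}

Apply \eqref{stab} to $F=f+t\phi$ with $\phi\in\CC_0^\infty(\X)$, and put $\varphi=\phi\circ h$. Then $K_G-1=2t^2|\varphi_{\bar w}|^2+O(t^3)$ and $4\int|\varphi_{\bar w}|^2=\int\|D\varphi\|^2$. Hence
\begin{equation}\label{coer}
\int_\X\omega\,D^2W(Df)[D\phi,D\phi]\,d\lambda\ge c\int_\X\|D\phi\|^2d\lambda,\qquad \phi\in W^{1,2}_0(\X).
\end{equation}
Here $c>0$ depends only on $\Psi$, $\min\omega$ and bounds for $Df$ and $Dh$. Applied to affine mappings with $\omega=1$, this shows that $W$ satisfies the strict Legendre--Hadamard condition on $\{\det A>0\}$. So \eqref{EL} is a strongly elliptic system.

\subsection{The equation for $T$}
Suppose now that $\omega$ is smooth and that $f$ is stationary and smooth on $\overline\X$, with $\Phi\not\equiv0$. Near a point where $T\ne0$ put
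\[
u+iv=\Bigl(\int\sqrt\Phi\,dw\Bigr)\circ f .
\]
The mapping $h$ stretches most along the horizontal trajectories of $\Phi$. Hence $\nabla u\perp\nabla v$ and $|\nabla v|=\Lambda|\nabla u|$. By \eqref{R} there is a real function $\beta$ with
\begin{equation}\label{frame}
\nabla u=e^{P+i\beta},\qquad\nabla v=ie^{Q+i\beta},\qquad T=-Re^{-2i\beta},
\end{equation}
where $P+Q=\log(\omega R)$ and $Q-P=\sigma$. Let $\partial_1,\partial_2$ be the derivatives in the directions $e^{i\beta}$ and $ie^{i\beta}$. The two fields in \eqref{frame} have no curl, that is, $\partial_1\beta=\partial_2P$ and $\partial_2\beta=-\partial_1Q$. Substituting this in the formula for $T$ and using $d\Psi(K)=R\,d\sigma$, we obtain
\begin{equation}\label{Teq}
T_{\bar z}=\partial_z\Psi(K)-T\,\partial_{\bar z}\log\omega .
\end{equation}

Put
\begin{equation}\label{ell}
\ell=\frac{d\log R}{d\sigma}=\coth\sigma+\varepsilon(K)\tanh\sigma,\qquad
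\kappa=\frac{\ell-1}{\ell+1}.
\end{equation}
By \eqref{adm}, $\ell\ge\ell_0>1$ with $\ell_0$ depending only on $\Psi$. Since $d\Psi(K)=dR/\ell$, equation \eqref{Teq} gives
\begin{equation}\label{qr}
|T_{\bar z}|\le k|T_z|+|T|\,|\nabla\log\omega|,\qquad k=\frac1{2\ell_0-1}<1 .
\end{equation}

\begin{lemma}\label{maxp}
Let $s>2$. There are $C$ and $\gamma>0$, depending only on $\X$, $\Psi$, $s$ and a bound for $\|\nabla\log\omega\|_s$, such that
\[
\max_{\overline\X}|T|\le C\max_{\partial\X}|T|,\qquad
|T(z_1)-T(z_2)|\le C\Bigl(\frac{|z_1-z_2|}{d}\Bigr)^{\gamma}\max_{\overline\X}|T|
\]
whenever $z\in\X$, $d=\dist(z,\partial\X)$ and $|z_1-z|,|z_2-z|\le d/2$.
\end{lemma}

\begin{proof}
By \eqref{qr}, $T_{\bar z}=\nu T_z+cT$ with $|\nu|\le k$ and $|c|\le|\nabla\log\omega|$. Extend $\nu$ and $c$ by zero. The equation $\eta_{\bar z}=\nu\eta_z+c$ has a solution bounded in $W^{1,s_0}(\X)$ for some $s_0>2$ \cite[Chapter 5]{AIMb}. Then $Te^{-\eta}$ is quasiregular. So it obeys the maximum principle and the usual interior H\"older estimate.
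\end{proof}

\subsection{Two results from function theory and elliptic theory}

\begin{proposition}[{\cite[Chapter II]{LV}}]\label{circ}
If $F:\mathbf C\to\mathbf C$ is quasiconformal with maximal dilatation $\Lambda_0$, then for all $z_0$ and $t>0$
\[
\max_{|z-z_0|=t}|F(z)-F(z_0)|\le e^{\pi\Lambda_0}\min_{|z-z_0|=t}|F(z)-F(z_0)| .
\]
\end{proposition}

\begin{proposition}\label{schauder}
Let $f\in\CC^{1,\gamma}(\overline\X)$, $\gamma>0$, be a weak solution of \eqref{EL} with $J_f>0$ on $\overline\X$. If $\omega\in\CC^{n-1,\alpha}(\overline\X)$ is positive and $f|_{\partial\X}\in\CC^{n,\alpha}$, then $f\in\CC^{n,\alpha}(\overline\X)$.
\end{proposition}

This is the Schauder theory of the Dirichlet problem for strongly elliptic systems; see \cite[Chapter 6]{Mo} and \cite[Chapter 5]{GM}. Freezing the coefficients raises the exponent from $\gamma$ to $\min(2\gamma,\alpha)$. Higher derivatives are obtained from difference quotients.

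\section{Proof of the bound for the distortion}\label{dist}

In this section, and in Sections~\ref{lip} and \ref{key}, we fix $s>2$ and $B\ge1$ and assume the following.

\begin{itemize}
\item $g$ is a smooth orientation preserving diffeomorphism of $\mathbf C$ which is $B$-bi-Lipschitz, $\|g\|_{W^{2,s}(\X)}\le B$, and $\Y=g(\X)$.
\item $\omega$ is smooth and $\|\log\omega\|_{W^{1,s}(\X)}\le B$.
\item $f\in\F(g)$ is a stationary diffeomorphism, smooth on $\overline\X$.
\end{itemize}
The \emph{data} are $\X$, $\Psi$, $s$ and $B$.

\begin{proposition}\label{bound}
The number $M=\max_{\overline\X}K$ is bounded in terms of the data.
\end{proposition}

We may assume $M>3$. In this section and in Section~\ref{key}, $C$ denotes a quantity of the form $C_0L(M)^{C_0}$, where $C_0$ depends only on the data and may change from line to line. For $\Psi(t)=t^p$ it is an ordinary constant. By \eqref{adm} it is enough to prove
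\begin{equation}\label{goal}
\Psi(M)\le CM .
\end{equation}

Convexity and the inequality $(t\Psi')'\le L\Psi'$ show that the three functions
\begin{equation}\label{comp}
\Psi(K),\qquad K\Psi'(K)=R\coth\sigma,\qquad 1+R
\end{equation}
are comparable up to a factor $C$. By Lemma~\ref{min}, $\E_\Psi[f]\le\E_\Psi[g]$. Hence, by \eqref{R},
\begin{equation}\label{L1}
\int_\X(1+|T|)\,d\lambda+\int_\Y|\Phi|\,d\lambda\le C .
\end{equation}

Fix two smooth vector fields $V_1,V_2$ on $\overline\X$, tangent to $\partial\X$, such that $|V_1|=1$ on $\partial\X$ and $|V_1|+|V_2|>0$ on $\overline\X$. Let $V$ be either of them, and put
\[
\tilde V=(\partial_Vg)\circ g^{-1},\qquad H=1+|\nabla\log\omega| .
\]
Then $\|\tilde V\|_{W^{1,s}}+\|H\|_s\le C$. Since $f=g$ on $\partial\X$, we have $(\partial_Vf)\circ h=\tilde V$ on $\partial\Y$. Define on $\Y$
\begin{align*}
\cA&=\Bigl(\frac{|V|^2|\nabla T|^2}{1+|T|}\Bigr)\circ h\cdot J_h,\\
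\cR&=\bigl((1+|T|)H^2\bigr)\circ h\cdot J_h+|\Phi'|\,|\nabla\tilde V|+|\Phi|\,|\nabla\tilde V|^2 .
\end{align*}
For $w_0\in\partial\Y$ let
\[
\Y_r=\{w\in\Y:|w-w_0|<r\},\qquad S_r=\{w\in\Y:|w-w_0|=r\}.
\]
If $r\le r_0$, where $r_0>0$ depends on the data, then $S_r$ is a single arc with both ends on $\partial\Y$.

\begin{lemma}[The key lemma]\label{keylemma}
There is a function $\cD\ge\cA$ on $\Y$ with the following properties.
\begin{enumerate}
\item[(a)] $\displaystyle\int_\Y\cD\,d\lambda\le C\int_\Y\cR\,d\lambda$.
\item[(b)] If $w_0\in\partial\Y$, $r\le r_0$ and $K\circ h\ge2$ on $S_r$, then
\[
\int_{\Y_r}\cD\,d\lambda\le CMr\int_{S_r}\cD\,|dw|+C\int_{\Y_r}\cR\,d\lambda .
\]
\end{enumerate}
\end{lemma}

We postpone the proof to Section~\ref{key}.

\begin{proof}[Proof of Proposition~\ref{bound}]
\emph{Step 1. The error term.} Choose $m<\infty$ so large that
\[
\delta:=\frac12-\frac1m-\frac1s>0,
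\]
and let $1/q=1/2+1/m$. Put
\[
U=(1+|T|)^{1/2},\qquad I=1+\int_\X\frac{|\nabla T|^2}{1+|T|}\,d\lambda<\infty .
\]
By \eqref{L1} and the Gagliardo--Nirenberg inequality, $\|U\|_m\le CI^{1/2-1/m}$. H\"older's inequality then gives $\|T\|_{W^{1,q}}\le CI^{1-1/m}$. We claim that also
\begin{equation}\label{Phi}
\|\Phi\|_{W^{1,q}(\Y)}\le CI^{1-1/m}.
\end{equation}

Take $V=V_1$ and $\Xi=\Phi\tilde V^2$. We have $(\Phi\circ f)(\partial_Vf)^2=(\partial_Vu+i\partial_Vv)^2$, and by \eqref{frame} the imaginary part of this is $-\omega\im(TV^2)$. Therefore
\[
\im\Xi=-\bigl(\omega\im(TV^2)\bigr)\circ g^{-1}\quad\text{on }\partial\Y .
\]
Moreover $\Delta\im\Xi=4\im\partial_w(\Xi_{\bar w})$ and $\Xi_{\bar w}=2\Phi\tilde V\tilde V_{\bar w}$. We apply the $W^{1,q}$ estimate for the Dirichlet problem in $\Y$. Its constant depends only on the data, because $g$ is bounded in $\CC^{1,1-2/s}(\overline\X)$. Since $|\nabla\Xi|\le C(|\nabla\im\Xi|+|\Xi_{\bar w}|)$, we obtain
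\[
\|\nabla\Xi\|_q\le C\|T\|_{W^{1,q}}+C\|\Phi\|_{q_1},\qquad \frac1{q_1}=\frac1q-\frac1s .
\]
Near $\partial\Y$ we have $|\tilde V|\ge1/C$, and away from $\partial\Y$ we can use \eqref{L1} and Cauchy's estimate. Thus
\[
\|\Phi\|_{W^{1,q}}\le C\bigl(1+\|T\|_{W^{1,q}}+\|\Phi\|_{q_1}\bigr).
\]
As $q_1<m$ and $W^{1,q}\subset L^m$, the last term is absorbed by interpolation with \eqref{L1}. This proves \eqref{Phi}.

By H\"older's inequality, for either choice of $V$ and every measurable $Z\subset\Y$,
\begin{equation}\label{err}
\int_Z\cR\,d\lambda\le CI^{1-1/m}\bigl(\lambda(Z)^\delta+\lambda(h(Z))^\delta\bigr).
\end{equation}
Lemma~\ref{keylemma}(a), applied to $V_1$ and to $V_2$, now gives $I\le CI^{1-1/m}$. Consequently
\begin{equation}\label{global}
I\le C,\qquad\int_\Y\cD\,d\lambda\le C .
\end{equation}

\emph{Step 2. Decay on half-discs.} From now on $V=V_1$. Let $z_0\in\partial\X$ be a point with $K(z_0)>3$, and let $w_0=f(z_0)$. Choose $t_0>0$, depending only on $\X$, so that:
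\begin{itemize}
\item $|V|\ge1/2$ within distance $t_0$ of $\partial\X$;
\item every circle of radius at most $t_0$ about $z_0$ meets $\partial\X$;
\item $\X$ contains an open sector with vertex $z_0$, opening $\pi/2$ and radius $2t_0$.
\end{itemize}
Extend $f$ by $g$ outside $\X$. The extension is quasiconformal with maximal dilatation at most $\max(2M,B^2)$, and it is $B$-bi-Lipschitz on $\partial\X$. By Proposition~\ref{circ} there is $c_1$, depending only on the data, such that
\begin{equation}\label{scales}
e^{-c_1M}|z-z_0|\le|f(z)-w_0|\le e^{c_1M}|z-z_0|,\qquad|z-z_0|\le t_0 .
\end{equation}
Put $r_*=t_0e^{-c_1M}$. Enlarging $c_1$, we may assume $r_*\le r_0$. For $r\le r_*$ the set $h(\Y_r)$ lies within distance $t_0r/r_*$ of $z_0$. So \eqref{err} and \eqref{global} give
\begin{equation}\label{errr}
\int_{\Y_r}\cR\,d\lambda\le C(r/r_*)^\delta .
\end{equation}

Let $r_1$ be the least $r\le r_*$ such that $K\circ h\le3$ on all of $S_r$, and let $r_1=r_*$ if there is no such $r$. Then $r_1>0$. Put $D(r)=\int_{\Y_r}\cD\,d\lambda$. We claim that for almost every $r<r_1$
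\begin{equation}\label{ode}
D(r)\le CMrD'(r)+C(r/r_1)^\delta .
\end{equation}
If $K\circ h\ge2$ on $S_r$, this is Lemma~\ref{keylemma}(b) together with \eqref{errr}. Otherwise $S_r$ contains an arc on which $K\circ h$ runs through $[2,3]$. On that arc $|\nabla(K\circ h)|^2\le C\cA$, so $1\le CrD'(r)$ by the Cauchy--Schwarz inequality. In this case \eqref{ode} follows from \eqref{global}.

Let $\gamma=1/(CM)$, where $C$ is at least the constant in \eqref{ode} and is so large that $\gamma\le\delta/2$ and $c_1M\gamma\le1$. Then
\[
(r^{-\gamma}D)'\ge-C\gamma\,r^{-\gamma-1}(r/r_1)^\delta .
\]
Integrating from $r$ to $r_1$ and using \eqref{global}, we get
\begin{equation}\label{decay}
D(r)\le C(r/r_1)^\gamma,\qquad0<r\le r_1 .
\end{equation}

\emph{Step 3. Conclusion.} Put $t_1=e^{c_1M}r_1\le t_0$, and let $A(t)$ be the integral of $|\nabla U|^2$ over $\{z\in\X:|z-z_0|<t\}$. Then
\begin{equation}\label{A}
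A(t)\le C(t/t_1)^\gamma,\qquad0<t\le t_1 .
\end{equation}
Indeed, for $t\le e^{-2c_1M}t_1$ we have $A(t)\le CD(e^{c_1M}t)$ by \eqref{scales}. So \eqref{A} follows from \eqref{decay}, since $e^{2c_1M\gamma}\le e^2$. For larger $t$ we have $(t/t_1)^\gamma\ge e^{-2}$, and \eqref{A} follows from \eqref{global}.

Consider the radii of length $t_1$ of the sector at $z_0$, and let $\Sigma$ be their union. If $r_1<r_*$, then by \eqref{scales} each radius meets $h(S_{r_1})$, where $U\le C$. If $r_1=r_*$, then $t_1=t_0$, and by \eqref{L1} the minimum of $U$ on a radius is at most $C$ on average. In both cases, integration along the radii and averaging give
\begin{align*}
U(z_0)&\le C+C\int_\Sigma\frac{|\nabla U|}{|z-z_0|}\,d\lambda\\
&\le C+C\Bigl(\int_0^{t_1}(t/t_1)^{-\gamma/2}\,dA(t)\Bigr)^{1/2}
\Bigl(\int_0^{t_1}(t/t_1)^{\gamma/2}\,\frac{dt}t\Bigr)^{1/2}.
\end{align*}
The first integral in the last line is at most $C$, by \eqref{A} and an integration by parts. The second equals $2/\gamma$. Hence $|T(z_0)|\le C/\gamma\le CM$.

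The same bound is trivial at boundary points where $K\le3$. By Lemma~\ref{maxp} it holds on $\overline\X$, and \eqref{goal} follows from \eqref{comp}.
\end{proof}

\section{Proof of Lipschitz and $\CC^{1,\gamma}$ continuity}\label{lip}

We keep the assumptions of Section~\ref{dist}. By Proposition~\ref{bound}, constants may now depend on $M$.

\begin{proposition}\label{apriori}
There are $\gamma>0$ and $C$, depending only on the data, such that $\|f\|_{\CC^{1,\gamma}(\overline\X)}\le C$ and $J_f\ge1/C$.
\end{proposition}

\begin{proof}
Extended by $g$, the mapping $f$ is quasiconformal in $\mathbf C$, hence quasisymmetric, with bounds depending on the data. Let $z\in\X$, let $z_0$ be a nearest boundary point, and put $d=|z-z_0|$. Choose $z_1\in\partial\X$ with $|z_1-z_0|$ comparable to $d$. Then $|f(z)-f(z_0)|$ is comparable to $|g(z_1)-g(z_0)|$, and so to $d$. It follows that the mappings
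\[
\zeta\mapsto\frac{f(z+d\zeta)-f(z)}d
\]
lie in a fixed compact family of quasiconformal mappings. By Lemma~\ref{maxp} their Beltrami coefficients are uniformly H\"older continuous on $|\zeta|\le1/2$. A quasiconformal mapping with H\"older continuous coefficient is a $\CC^1$ diffeomorphism, with Schauder estimates \cite[Chapter 15]{AIMb}. By compactness, $\|Df(z)\|\le C$ and $J_f(z)\ge1/C$.

Thus $Df$ takes values in a fixed compact subset of $\{\det A>0\}$, and \eqref{coer} holds with a uniform constant. Let $V$ be a smooth vector field tangent to $\partial\X$, and put $\phi=\partial_V(f-g)\in W^{1,2}_0(\X)$. Test \eqref{EL} with $\partial_V\chi$, where $\chi\in\CC_0^\infty(\X,\mathbf C)$, and integrate by parts. This gives
\[
\int_\X\omega\,D^2W(Df)[D\phi,D\chi]\,d\lambda=\int_\X\langle Z,D\chi\rangle\,d\lambda,
\]
where $|Z|\le C_V(1+|D^2g|+|\nabla\omega|)$ is bounded in $L^s$.

The coefficients on the left are bounded, and the form is coercive by \eqref{coer}. This gives a bound for $\|D\phi\|_2$, and Caccioppoli's inequality on interior and boundary discs. The Sobolev--Poincar\'e inequality and Gehring's lemma \cite[Chapter 6]{GM} then yield $\|D\phi\|_{s_1}\le C_V$ for some $s_1\in(2,s]$ depending on the data.

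Finitely many fields $V$ control in this way all second derivatives of $f$, except the second normal derivative near $\partial\X$. By the Legendre--Hadamard condition, \eqref{EL} can be solved for that derivative. So $\|f\|_{W^{2,s_1}}\le C$, and we take $\gamma=1-2/s_1$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proof}

\emph{Step 1. Reductions.} Map a circle domain conformally onto $\X$, by $\chi$ say. This replaces $f$ by $f\circ\chi$ and $\omega$ by $(\omega\circ\chi)|\chi'|^2$. By Proposition~\ref{kellogg} we may therefore assume that $\partial\X$ is smooth and $\omega\in\CC^{n-1,\alpha}(\overline\X)$.

We may also assume that, for some $s>2$,
\begin{equation}\label{W2s}
\log\omega\in W^{1,s}(\X),\qquad f_0\in W^{2,s}(\X).
\end{equation}
This is clear for $n\ge2$. Let $n=1$, so that $\alpha>1/2$, and let $d$ be a smooth function comparable to the distance to $\partial\X$. Then $|\chi''|\le Cd^{\alpha-1}$, and $d^{\alpha-1}\in L^s$ for $2<s<1/(1-\alpha)$. This gives the first condition. For the second, mollify $f_0$ at scale $\epsilon d(z)$. The new mapping has the same boundary values, and its second derivatives are $O(d^{\alpha-1})$. It tends to $f_0$ in $\CC^1$ as $\epsilon\to0$. So for small $\epsilon$ it is a diffeomorphism that defines the same class $\F(f_0)$.

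By Lemma~\ref{min} and Proposition~\ref{schauder}, it now suffices to find in $\F(f_0)$ a stationary diffeomorphism of class $\CC^{1,\gamma}(\overline\X)$. The regularity of its inverse then follows from the inverse function theorem.

\emph{Step 2. Smooth data.} Let $\omega$ be smooth, and let $\mu\in\CC_0^\infty(\mathbf C)$ with $\|\mu\|_\infty\le k_0<1$. For $0\le t\le1$ let $g_t$ be the principal solution of $g_{\bar z}=t\mu g_z$. These are smooth diffeomorphisms of $\mathbf C$, and they depend continuously on $t$ with all derivatives.

The function $\eta=\log(g_t)_z$ solves $\eta_{\bar z}=t\mu\eta_z+t\mu_z$. So if $s$ is close enough to $2$ in terms of $k_0$, the $g_t$ satisfy the assumptions of Section~\ref{dist}. The bound $B$ depends only on $k_0$, on $\|\mu\|_{W^{1,s}}$, on the size of the support of $\mu$ and on $\|\log\omega\|_{W^{1,s}}$; see \cite[\S5.2]{AIMb}.

Let $\mathcal T$ be the set of $t\in[0,1]$ for which $\F(g_t)$ contains a stationary diffeomorphism $f_t$ that is smooth on $\overline\X$. The identity mapping shows that $0\in\mathcal T$. By Propositions~\ref{apriori} and \ref{schauder}, $\mathcal T$ is closed. Here and below we use that two uniformly close self-mappings of $\overline\X$ which fix $\partial\X$ are homotopic relative to $\partial\X$.

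To see that $\mathcal T$ is open, consider
\[
(t,\phi)\mapsto\dv\bigl(\omega\,DW(Dg_t+D\phi)\bigr),\qquad\phi\in\CC^{2,1/2}(\overline\X),\quad\phi|_{\partial\X}=0 .
\]
At a solution, its derivative in $\phi$ is coercive by \eqref{coer}. By Schauder theory it is an isomorphism onto $\CC^{1/2}(\overline\X)$. The implicit function theorem gives solutions for nearby $t$. They are $\CC^1$-close to a diffeomorphism and agree with $g_t$ on $\partial\X$, so they are diffeomorphisms in $\F(g_t)$. They are smooth by Proposition~\ref{schauder}. Hence $1\in\mathcal T$.

\emph{Step 3. General data.} By \eqref{W2s}, the Beltrami coefficient of $f_0$ extends to a compactly supported $\mu\in W^{1,s}(\mathbf C)$ with $\|\mu\|_\infty<1$. We may take $s$ as close to $2$ as Step 2 requires. Let $\mu_j$ and $\log\omega_j$ be smooth approximations of $\mu$ and $\log\omega$ in $W^{1,s}$, the $\mu_j$ being mollifications. Let $g^j$ and $g$ be the principal solutions for $\mu_j$ and $\mu$.

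Step 2 provides diffeomorphisms $f^j\in\F(g^j)$ that are stationary for the weight $\omega_j$. Proposition~\ref{apriori} applies to them with the same data for all $j$. So a subsequence converges in $\CC^1(\overline\X)$ to a diffeomorphism $\hat f\in\F(g)$ of class $\CC^{1,\gamma}$, which is stationary for $\omega$.

The mapping $f_0\circ g^{-1}$ is conformal, and it is a diffeomorphism of the closed domains with H\"older continuous derivative. Composition with it on the left does not change the distortion. Therefore $f=f_0\circ g^{-1}\circ\hat f$ is the required stationary diffeomorphism in $\F(f_0)$.\qed

\section{Proof of the key lemma (Lemma~\ref{keylemma})}\label{key}

We return to the notation of Section~\ref{dist}. Off the zeros of $\Phi$ define
\[
a=a_1+ia_2=\sqrt\Phi\cdot(\partial_Vf)\circ h,\qquad
b=b_1+ib_2=\sqrt\Phi\cdot\tilde V,
\]
and let $\psi=\psi_1+i\psi_2=a-b$. These functions are determined up to a common sign, so quadratic expressions in them are single valued. In particular this holds for the $1$-form
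\[
\Theta=-\psi_2\,da_1-\psi_1\,db_2 .
\]
We have $d\Theta=da_1\wedge da_2+db_1\wedge db_2-2\,da_1\wedge db_2$. Completing the square gives
\begin{equation}\label{identity}
d\Theta=\Bigl[\bigl(J_a-|\nabla a_1|^2\bigr)+|\nabla a_1+i\nabla b_2|^2+\bigl(J_b-|\nabla b_2|^2\bigr)\Bigr]\,d\lambda,
\end{equation}
where gradients and Jacobians are taken in $\Y$. We define
\[
\cD=\cA+|\nabla a_1+i\nabla b_2|^2+\cR .
\]

\emph{The third term of \eqref{identity}.} It equals $2\re(b_wb_{\bar w})-2|b_{\bar w}|^2$. Since $\Phi$ is holomorphic,
\[
b_wb_{\bar w}=\bigl(\tfrac12\Phi'\tilde V+\Phi\tilde V_w\bigr)\tilde V_{\bar w},\qquad
|b_{\bar w}|^2=|\Phi|\,|\tilde V_{\bar w}|^2 .
\]
Hence
\begin{equation}\label{third}
\bigl|J_b-|\nabla b_2|^2\bigr|+|b_{\bar w}|^2\le C\cR .
\end{equation}

\emph{The first term of \eqref{identity}.} We compute in $\X$, where $a_1\circ f=\partial_Vu$ and $a_2\circ f=\partial_Vv$. Put $\xi=\partial_VQ$ and $\tau=\partial_V\beta$. From $P+Q=\log(\omega R)$, $Q-P=\sigma$ and \eqref{ell} we get
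\[
\partial_VP=\kappa\xi+O(H),\qquad\partial_V\log R=(1+\kappa)\xi+O(H).
\]
Differentiating \eqref{frame} along $V$, we obtain
\begin{equation}\label{grads}
\begin{aligned}
\nabla(\partial_Vu)&=e^{P+i\beta}\bigl(\kappa\xi+i\tau+O(H)\bigr),\\
\nabla(\partial_Vv)&=e^{Q+i\beta}\bigl(-\tau+i\xi+O(H)\bigr),\\
\partial_VT&=T\bigl((1+\kappa)\xi-2i\tau+O(H)\bigr).
\end{aligned}
\end{equation}
The direction $e^{i\beta}$ is that of least stretching of $f$. So for any real function $y$ on $\Y$,
\[
\bigl(|\nabla y|^2\circ f\bigr)J_f=\Lambda\bigl(\partial_1(y\circ f)\bigr)^2+\Lambda^{-1}\bigl(\partial_2(y\circ f)\bigr)^2 .
\]
Recall that $e^{P+Q}=\Lambda e^{2P}=\Lambda^{-1}e^{2Q}=\omega R$, and put $E=(|\xi|+|\tau|)H+H^2$. Then \eqref{grads} gives
\begin{equation}\label{three}
\begin{aligned}
(J_a\circ f)\,J_f&=\omega R\,\bigl(\kappa\xi^2+\tau^2+O(E)\bigr),\\
\bigl(|\nabla a_1|^2\circ f\bigr)J_f&=\omega R\,\bigl(\kappa^2\xi^2+\Lambda^{-2}\tau^2+O(E)\bigr),\\
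\bigl(|\nabla a_2|^2\circ f\bigr)J_f&\le C\Lambda^2R\,(\xi^2+\tau^2+H^2).
\end{aligned}
\end{equation}

Subtract the second line from the first. By \eqref{ell}, $\kappa$ is bounded away from zero and $1-\kappa\ge1/\ell\ge(\tanh\sigma)/L(M)$. Also $1-\Lambda^{-2}\ge\tanh\sigma$. Thus the coefficients $\kappa(1-\kappa)$ and $1-\Lambda^{-2}$ are both at least $C^{-1}\tanh\sigma$. Absorbing the mixed term of $E$ by Young's inequality, we get
\[
\bigl((J_a-|\nabla a_1|^2)\circ f\bigr)J_f\ge C^{-1}R\tanh\sigma\,(\xi^2+\tau^2)-CR\coth\sigma\,H^2 .
\]
By \eqref{comp}, $R\coth\sigma$ is comparable to $1+R$, and so $R\tanh\sigma$ is comparable to $R^2/(1+R)$. Moreover $|\partial_VT|\ge|V|(|T_z|-|T_{\bar z}|)$, so \eqref{qr} and \eqref{grads} imply
\[
|V|^2|\nabla T|^2\le C|\partial_VT|^2+CR^2H^2\le CR^2(\xi^2+\tau^2+H^2).
\]
Therefore $J_a-|\nabla a_1|^2\ge C^{-1}\cA-C\cR$. Together with \eqref{identity} and \eqref{third}, this proves
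\begin{equation}\label{positive}
d\Theta\ge\bigl(C^{-1}\cD-C\cR\bigr)\,d\lambda .
\end{equation}

\emph{Proof of} (a). We have $\psi=\sqrt\Phi\,\varphi$, where $\varphi=(\partial_Vf)\circ h-\tilde V$ is smooth on $\overline\Y$ and vanishes on $\partial\Y$. The product $|\sqrt\Phi|\,|\nabla\sqrt\Phi|$ is bounded by $|\Phi'|$. So $|\Theta|\le c_f|\varphi|$, with a constant $c_f$ depending on $f$. Thus $\Theta$ is bounded and tends to zero at $\partial\Y$.

Exhaust $\Y$ by inner parallel domains, remove small discs about the zeros of $\Phi$, and apply Stokes' theorem. The boundary terms tend to zero. Since $\cR$ is integrable, \eqref{positive} and monotone convergence give (a).

\emph{Proof of} (b). The arc $S_r$ contains no zero of $\Phi$. The same argument in $\Y_r$ gives
\begin{equation}\label{stokes}
\int_{\Y_r}\cD\,d\lambda\le C\Bigl|\int_{S_r}\Theta\Bigr|+C\int_{\Y_r}\cR\,d\lambda .
\end{equation}
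Where $K\ge2$ we have $1+R\le CR$, and so the last line of \eqref{grads} yields
\[
R(\xi^2+\tau^2)\le C\frac{|V|^2|\nabla T|^2}{1+|T|}+CRH^2 .
\]
Since $\Lambda\le2M$, \eqref{three} shows that on $S_r$
\[
|\nabla a_1|\le C\sqrt\cD,\qquad|\nabla a_2|\le CM\sqrt\cD .
\]
By the definition of $\cD$ we also have $|\nabla b_2|\le|\nabla a_1|+\sqrt\cD\le C\sqrt\cD$. By \eqref{third}, $|\nabla b_1|\le|\nabla b_2|+2|b_{\bar w}|\le C\sqrt\cD$.

Choose a branch of $\sqrt\Phi$ along $S_r$. As $\psi$ vanishes at the ends of this arc,
\[
\max_{S_r}|\psi|\le CM\int_{S_r}\sqrt\cD\,|dw| .
\]
The form $\Theta$ involves only the differentials $da_1$ and $db_2$, whose bounds contain no factor $M$. Hence
\[
\Bigl|\int_{S_r}\Theta\Bigr|\le CM\Bigl(\int_{S_r}\sqrt\cD\,|dw|\Bigr)^2\le CMr\int_{S_r}\cD\,|dw| .
\]
With \eqref{stokes} this proves (b).\qed

\section{Concluding remark}\label{final}

The restriction $n+\alpha>3/2$ enters only through \eqref{W2s}. It is inherent in the method. The key lemma estimates second derivatives of $f$ in $L^2$, and this requires boundary values with $3/2$ derivatives in $L^2$. We have no proof for rougher data, and we know of no counterexample.

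\begin{conjecture}
Theorem~\ref{main} also holds for $n=1$ and $0<\alpha\le1/2$.
\end{conjecture}

\end{document}
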